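# Essentially non-branching CD(K,N) spaces are semi-locally simply connected and have Lie isometry groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every essentially non-branching CD(K,N) space with $N<\infty$ is semi-locally simply connected, and so has a simply connected universal cover. We also prove that the isometry group of every essentially non-branching MCP(K,N) space is a Lie group. These statements were known under infinitesimal Hilbertianity and under hypotheses on tangent cones, respectively. We use Wang's idea of turning stability of local covers into null-homotopies. The stability comes from a new averaging argument for small groups of isometries, which needs no splitting theorem and no regular points.

## 1. Introduction

Throughout, $(X,d,m)$ is a complete separable geodesic space with a fully supported Borel measure that is finite on bounded sets. We take $K\in\mathbb R$ and $1<N<\infty$. The space is *essentially non-branching* if every optimal geodesic plan between absolutely continuous measures is concentrated on a set of geodesics no two of which share an initial segment. This class contains RCD(K,N) spaces and smooth reversible Finsler manifolds. It is the setting in which the Lott–Sturm–Villani condition CD(K,N) is known to be local [5, 9].

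### Previous results

*Universal covers.* Bacher and Sturm [1, §7] lifted curvature-dimension bounds to the universal cover of a non-branching space and proved that $\pi_1$ is finite when $K>0$. They had to assume semi-local simple connectedness. Sormani and Wei [13] constructed universal covers of Ricci limit spaces, and Mondino and Wei [12] did so for RCD\*(K,N) spaces. Wang [18, 19] proved that both classes are semi-locally simply connected.

These last results rest on the splitting theorem and on Euclidean tangent cones, both of which fail for CD(K,N) spaces. To my knowledge, even the existence of a universal cover was open for non-branching CD(K,N) spaces.

*Isometry groups.* Guijarro and Santos-Rodríguez [8] and Sosa [14] proved that RCD\*(K,N) spaces have Lie isometry groups. This extended work of Cheeger–Colding and Colding–Naber on Ricci limits. Sosa also treated essentially non-branching spaces with the measure contraction property MCP(K,N). He required almost all tangent cones to be Euclidean, or to satisfy a similar uniform condition excluding small groups of isometries.

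No such information on tangents is known in general. The available structure theorems assume uniqueness of tangents [11] or non-collapsing [10].

### New results

**Theorem A.** *Let $X$ be an essentially non-branching CD(K,N) space. For every $p\in X$ and $R>0$ there is $r>0$ such that every loop in $B_r(p)$ is contractible in $B_R(p)$. In particular, $X$ is semi-locally simply connected.*

**Theorem B.** *Let $X$ be an essentially non-branching MCP(K,N) space. Then $\operatorname{Iso}(X,d)$ is a Lie group. Hence so is its closed subgroup of measure-preserving isometries.*

**Corollary C.** *An essentially non-branching CD(K,N) space $X$ has a simply connected universal cover, which is again an essentially non-branching CD(K,N) space. Moreover:*

1. *If $X$ is compact, then $\pi_1(X)$ is finitely presented.*
2. *If $K>0$, then $\pi_1(X)$ is finite.*
3. *If $K=0$, then every finitely generated subgroup of $\pi_1(X)$ has polynomial growth of degree at most $N$.*

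Both theorems fail for $N=\infty$, as the $\ell^2$-product of circles of lengths $2^{-j}$ shows. Theorem B fails without essential non-branching [14, Proposition 1.5]. We make no claim about Theorem A for branching spaces.

### Method

The key idea of [19] is that if the $\delta$-covers of a ball stabilize near its centre as $\delta\to0$, then small loops can be filled by an infinite iteration of discs with holes. We use this in Section 6.

The new work is the proof of stability. A tower of covers that does not stabilize produces arbitrarily small compact groups $H$ acting on a limit space. For a pair $(x,y)$, we consider the rank of $d(x,y)$ among the numbers $d(hx,y)$, $h\in H$. Averaging shows that the mean rank is asymptotically the middle one. The triangle inequality along a geodesic makes this impossible unless most of the distances are tied. Essential non-branching rules out the ties. The same argument proves Theorem B.

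## 2. Quoted results

Geodesics are minimizing, have constant speed and are defined on $[0,1]$. An *optimal plan* is a probability measure $\nu$ on geodesics whose endpoint coupling is optimal for the cost $d^2$. We write $\mu_t$ for the law of $\gamma_t$ under $\nu$, and $\rho_t$ for its density when it has one. The length of $\gamma$ is $\ell(\gamma)$.

Restricting an optimal plan to a time interval, or to a set of positive measure and normalizing, gives an optimal plan [17, Chapter 7]. CD(K,N) implies both CD\*(K,N) and MCP(K,N), and MCP(K,N) spaces are proper [1, 6, 16].

**(T1)** (Cavalletti–Mondino [6, Theorem 1.1].) Let $X$ be an essentially non-branching MCP(K,N) space. Let $\mu_0\ll m$ and $\mu_1$ be probability measures with bounded support. Then there is a unique optimal plan from $\mu_0$ to $\mu_1$. Under this plan $\gamma$ is almost surely a function of $\gamma_0$, and $\mu_t\ll m$ for $t<1$. If both supports lie in a set of diameter $D$, then
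$$\|\rho_t\|_\infty\le (1-t)^{-N}e^{Dt\sqrt{(N-1)K^-}}\,\|\rho_0\|_\infty .$$

**(T2)** Suppose in addition that $X$ is CD(K,N) and $\mu_1\ll m$. Fix $\kappa>0$ with $K\ge -N\kappa^2$. The CD\*(K,N) inequality at $t=1/2$ shows that the unique optimal plan satisfies
$$\int\rho_{1/2}(\gamma_{1/2})^{-1/N}d\nu\ \ge\ \int\frac{\rho_0(\gamma_0)^{-1/N}+\rho_1(\gamma_1)^{-1/N}}{2\cosh(\kappa\ell(\gamma)/2)}\,d\nu .$$

**(GY)** (Gleason–Yamabe; see [20].) A locally compact group is a Lie group if and only if some neighbourhood of the identity contains no nontrivial subgroup. Every locally compact group has an open subgroup $G'$ with a compact normal subgroup $H$ such that $G'/H$ is a Lie group.

## 3. Small groups of isometries force ties

Call a tuple $(x_0,\dots,x_k)$ *aligned* if $d(x_0,x_k)=\sum_a d(x_a,x_{a+1})$. Subtuples of aligned tuples are aligned.

**Lemma 1.** *Let $(Z,d)$ be a compact metric space with a finite Borel measure $\mu$. Let $H_i$ be compact metrizable groups, with Haar probability measures $\lambda_i$, acting continuously on $Z$ by $\mu$-preserving isometries. Assume:*

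* *$\sup\{d(hx,x):h\in H_i,\ x\in Z\}\to0$ as $i\to\infty$;*
* *there is a probability measure $\Pi$ on aligned quadruples $(x_0,x_1,x_2,x_3)$ under which the law of each pair $(x_a,x_b)$, $a<b$, is absolutely continuous with respect to $\mu\otimes\mu$.*

*Then for all large $i$ there is a set of pairs $(x,y)$ of positive $\mu\otimes\mu$-measure on which*
$$d(hx,y)\ge d(x,y)\ \text{ for all }h\in H_i,\qquad \lambda_i\{h:d(hx,y)=d(x,y)\}>\tfrac12. \tag{1}$$

**Proof.** Write $\mathbb E$ for integration against $\Pi$. Put $\Delta_h(x,y)=d(x,y)-d(hx,y)$ and
$$s_i(x,y)=\int\operatorname{sgn}\Delta_h(x,y)\,d\lambda_i(h),\qquad u_i(x,y)=\lambda_i\{h:\Delta_h(x,y)\neq0\},$$
where $\operatorname{sgn}0=0$.

*Step 1: averaging.* Let $A_i\varphi(x,y)=\int\varphi(gx,y)\,d\lambda_i(g)$. This operator is symmetric and is a contraction of $L^1(\mu\otimes\mu)$. For continuous $f$ we have $A_if\to f$ uniformly. Hence $A_if\to f$ in $L^1$ for all $f\in L^1$.

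Take $f$ to be the density of the law of $(x_a,x_b)$. For any Borel functions with $|\varphi_i|\le1$ we get
$$\big|\mathbb E\,(A_i\varphi_i-\varphi_i)(x_a,x_b)\big|\le\|A_if-f\|_{L^1}\longrightarrow0. \tag{2}$$

*Step 2: the averages of $s_i$ and $s_i^2$.* We claim that
$$A_is_i=0,\qquad A_iu_i\le 3A_i(s_i^2). \tag{3}$$
Fix $(x,y)$. Let $F,F',F''$ be independent copies of $d(gx,y)$, where $g$ has law $\lambda_i$. By invariance of Haar measure,
$$A_is_i=\mathbf E\operatorname{sgn}(F-F')=0,\qquad A_iu_i=\mathbf P(F\ne F'),$$
$$A_i(s_i^2)=\mathbf E\big[\operatorname{sgn}(F-F')\operatorname{sgn}(F-F'')\big].$$
Sum the last integrand over the three cyclic permutations of $(F,F',F'')$. The sum is $0$ if the three numbers are all equal and is $1$ otherwise. Thus $3A_i(s_i^2)$ is the probability that they are not all equal, which is at least $\mathbf P(F\neq F')$. This proves (3).

*Step 3: the triangle inequality.* Let $(x,z,w)$ be aligned. Since $d(ghx,w)\le d(hx,z)+d(gz,w)$, we have
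$$\Delta_{gh}(x,w)\ge\Delta_h(x,z)+\Delta_g(z,w). \tag{4}$$
Take in turn $g=e$, $h=e$ and $g=h^{-1}$. Passing to signs and integrating shows that the three quantities
$$s_i(x,w)-s_i(x,z),\qquad s_i(x,w)-s_i(z,w),\qquad -s_i(x,z)-s_i(z,w) \tag{5}$$
are nonnegative.

Apply this to the triples $(x_0,x_1,x_2)$ and $(x_1,x_2,x_3)$. By (2) and (3), $\mathbb E\,s_i(x_a,x_b)\to0$ for all $a<b$. The quantities (5) are therefore nonnegative with means tending to zero, so they tend to zero in $L^1(\Pi)$. Both $s_i(x,z)$ and $s_i(z,w)$ are linear combinations of them. Hence $s_i(x_a,x_{a+1})\to0$ in $L^1(\Pi)$ for $a=0,1,2$. Using (2) and (3) again,
$$\mathbb E\,u_i(x_a,x_{a+1})\le3\,\mathbb E\,s_i(x_a,x_{a+1})^2+o(1)\longrightarrow0 .$$

*Step 4: conclusion.* With $\Pi$-probability tending to one, each of the three sets
$$E_a=\{h\in H_i:\Delta_h(x_a,x_{a+1})=0\},\qquad a=0,1,2,$$
has measure greater than $1/2$. Consider such a quadruple. For every $g\in H_i$ the sets $E_2$ and $gE_1^{-1}$ meet, so $E_2E_1=H_i$. By (4), $\Delta_g(x_1,x_3)\ge0$ for every $g$. By (4) again, for every $h\in H_i$,
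$$0=\Delta_e(x_0,x_3)\ge\Delta_h(x_0,x_1)+\Delta_{h^{-1}}(x_1,x_3)\ge\Delta_h(x_0,x_1).$$
So $(x_0,x_1)$ satisfies (1). Its law is absolutely continuous with respect to $\mu\otimes\mu$, and the lemma follows. ∎

## 4. Contraction estimates on covers

Covers of balls are usually incomplete, so the globalization theorems do not apply to them directly. We prove the estimate we need by adapting the local-to-global arguments of [1, 7] and [17, Chapter 30].

Let $X$ be proper, $U\subset X$ connected and open, and $\pi:V\to U$ a connected covering. Give $V$ the lifted length metric and the lifted measure $m_V$. If $B_{3r}(\pi v)\subset U$ is evenly covered, then $\pi:B_r(v)\to B_r(\pi v)$ is a measure-preserving isometry. We call such a ball a *chart*. The radius of charts can be chosen uniformly over any compact subset of $U$.

Suppose $U=B_R(p)$, where $R=\infty$ is allowed, and $\pi(o)=p$. Then $\bar B_r(o)$ is compact for $r<R$. Indeed, there is $r_0>0$ such that all closed $r_0$-balls centred over $\bar B_r(p)$ are compact. If $s\le r$ and $\bar B_s(o)$ is compact, then finitely many of these balls cover $\bar B_{s+r_0/3}(o)$. The claim follows by induction.

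**Lemma 2.** *Let $X$ be an essentially non-branching CD(K,N) space and $V\to U$ a covering as above. Let $\nu$ be an optimal plan in $V$ with $\mu_0\ll m_V$. Suppose its geodesics lie in a compact set $Q$ and have length at most $L$, where $L>0$. Then:*

*(a) $\mu_t\ll m_V$ for all $t<1$.*

*(b) For each $t<1$, $\gamma$ is $\nu$-almost surely a Borel function of $\gamma_t$.*

*(c) For rational $t\in[0,1)$ and $\nu$-almost every $\gamma$,*
$$\rho_t(\gamma_t)\le\Big(\frac{\sinh\kappa L}{\kappa L}\Big)^N(1-t)^{-N}\rho_0(\gamma_0).$$

**Proof.** Choose $r_0$ so that $B_{r_0}(v)$ is a chart for every $v\in Q$. Partition $Q$ into finitely many Borel sets $P$ of diameter less than $r_0/2$. Choose $\tau>0$ with $L\tau<r_0/2$.

Let $I\ni t$ be a time interval of length at most $\tau$, and let $E\subset\{\gamma:\gamma_t\in P\}$ have positive measure. The normalized restriction of $\nu$ to $E$ and $I$ is optimal and lies in one chart. It is therefore an optimal plan in $X$, and so is its time reversal. We call these plans *pieces*.

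(a) Suppose $\mu_s\ll m_V$. Applying (T1) to the pieces starting at time $s$ gives $\mu_t\ll m_V$ for $s\le t<\min(s+\tau,1)$. Now iterate from $s=0$.

(b) By (a), we may apply (T1) to the forward and backward pieces starting at any time $t<1$. So $\gamma_t$ almost surely determines $\gamma$ on $[t-\tau,t+\tau]\cap[0,1]$. Repeating this finitely many times at the new endpoints determines all of $\gamma$.

(c) Write $\gamma=S_t(\gamma_t)$ as in (b). For a Borel set $E$ of geodesics, the time-$t$ marginal of $\nu|_E$ has density $\mathbf 1_{S_t^{-1}(E)}\rho_t$. For almost every $\gamma\in E$, its value at $\gamma_t$ is $\rho_t(\gamma_t)$.

Put $f_\gamma(t)=\rho_t(\gamma_t)^{-1/N}$. This is $\nu$-integrable because $m_V(Q)<\infty$. Let $a=1/k\le\tau/2$ with $k$ an integer, and put $T=1-a$. Apply (T2) to the pieces over $[t-a,t+a]$. The normalizing factors cancel and $E$ is arbitrary. So for almost every $\gamma$, writing $\ell=\ell(\gamma)$,
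$$2\cosh(\kappa\ell a)\,f_\gamma(t)\ge f_\gamma(t-a)+f_\gamma(t+a),\qquad t=a,2a,\dots,T-a. \tag{6}$$

The function
$$g(t)=f_\gamma(0)\,\frac{\sinh(\kappa\ell(T-t))}{\sinh(\kappa\ell T)},$$
interpreted as linear if $\ell=0$, satisfies (6) with equality. Also $f_\gamma-g\ge0$ at $t=0$ and $t=T$. If $f_\gamma-g$ had a negative minimum on the grid, then (6) would fail at the first point where it is attained. Hence $f_\gamma\ge g$ on the grid.

For rational $t$, let $k\to\infty$ through multiples of its denominator. This gives
$$f_\gamma(t)\ge f_\gamma(0)\frac{\sinh(\kappa\ell(1-t))}{\sinh\kappa\ell}\ge f_\gamma(0)\,(1-t)\frac{\kappa L}{\sinh\kappa L},$$
which is (c). ∎

**Definition.** Let $(V,o)$ be a pointed length space with $\bar B_{40}(o)$ compact. Let $m_V$ be a fully supported, locally finite Borel measure on $V$, and put $B=B_{20}(o)$. For $C\geq1$, call $(V,m_V,o)$ *$C$-contracting* if the following hold for every $y\in B$.

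* **(C1)** Almost every $x\in B$ is joined to $y$ by a unique geodesic $\gamma^{xy}$.
* **(C2)** For rational $t\in[0,1)$ and Borel $\varphi\ge0$,
$$\int_B\varphi(\gamma^{xy}_t)\,dm_V(x)\le C(1-t)^{-N}\int\varphi\,dm_V .$$

By Arzelà–Ascoli, the pairs in $B\times B$ joined by a unique geodesic form a Borel set, on which $\gamma^{xy}$ depends continuously on $(x,y)$. By (C1) and Fubini, this set has full measure.

**Lemma 3.** *There is $C=C(K,N)$ such that the following are $C$-contracting:*

*(i) every essentially non-branching MCP(K,N) space, with any base point;*

*(ii) every connected covering of a ball $B_{100}(p)$ in an essentially non-branching CD(K,N) space, with base point over $p$.*

**Proof.** Fix $y\in B$ and let $\mu_0$ be the normalized measure on $B$. Every geodesic plan from $\mu_0$ to $\delta_y$ is optimal. Its geodesics lie in $\bar B_{40}(o)$ and have length at most $40$.

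If (C1) failed, measurable selection would give two choices of geodesics to $y$ that differ on a set of positive measure. Under the average of the two resulting plans, $\gamma$ would not be a function of $\gamma_0$. This contradicts (T1) in case (i) and Lemma 2(b) in case (ii). Then (C2) is the density bound of (T1) or of Lemma 2(c), respectively. ∎

**Lemma 4.** *Let $(V,m_V,o)$ be $C$-contracting.*

*(a) For $0<\varepsilon\le1$, the size of an $\varepsilon$-separated subset of $\bar B_{19}(o)$ is bounded in terms of $\varepsilon$, $C$ and $N$.*

*(b) There is a probability measure on aligned quadruples in $B_2(o)$ under which each pair $(x_a,x_b)$, $a<b$, has law at most*
$$6^NC^2\,\frac{m_V\otimes m_V}{m_V(B_1(o))^2}.$$

**Proof.** (a) Fix a rational $t<1$ with $40(1-t)<\varepsilon/2$. By (C2), every $y\in\bar B_{19}(o)$ satisfies
$$m_V(B_{\varepsilon/2}(y))\ge C^{-1}(1-t)^Nm_V(B).$$
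For $y$ in an $\varepsilon$-separated set, these balls are disjoint subsets of $B$.

(b) Let $\omega=m_V\otimes m_V/m_V(B_1(o))^2$. Choose $(x,y)\in B_1(o)^2$ with law $\omega$, and put $x_a=\gamma^{xy}_{a/3}$. By (C2), each pair $(x_a,x_3)$ has law at most $3^NC\omega$. By symmetry, so does each pair $(x_0,x_b)$. In particular, $x_0$ and $x_2$ are almost surely joined by a unique geodesic, and $x_1$ is its midpoint. Applying (C2) with $t=1/2$ bounds the law of $(x_1,x_2)$ by $6^NC^2\omega$. ∎

## 5. Towers of covers stabilize

**Proposition 5.** *Let $X$ be an essentially non-branching CD(K,N) space. Let*
$$(B_{100}(p),p)\leftarrow(V_1,o_1)\leftarrow(V_2,o_2)\leftarrow\cdots$$
*be a tower of connected coverings, each regular over $B_{100}(p)$. Then there is $i$ such that $V_n\to V_i$ is injective on $B_9(o_n)$ for all $n\ge i$.*

**Proof.** Write $d_n$, $m_n$ and $G_n$ for the metric, the measure and the deck group of $V_n$ over $B_{100}(p)$. The maps $V_{n+1}\to V_n$ are $1$-Lipschitz and are equivariant for the natural homomorphisms $G_{n+1}\to G_n$. By Lemma 3, all the $V_n$ are $C$-contracting with the same $C$.

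*Step 1: the limit space.* For sequences $x=(x_n)$ and $y=(y_n)$ in $\varprojlim V_n$, write $d_n(x,y)=d_n(x_n,y_n)$. This is nondecreasing in $n$. Put $o=(o_n)$ and
$$d_\infty=\sup_nd_n,\qquad V_\infty=\{x:d_\infty(x,o)<\infty\}.$$
Balls centred at $o$ are taken in $(V_\infty,d_\infty)$. Lifting a path to every level gives the following property.

> **(L)** If $y\in V_\infty$ and a path of length $\ell$ in $V_i$ joins $y_i$ to $v$, then there is $x\in V_\infty$ with $x_i=v$ and $d_\infty(x,y)\le\ell$.

The ball $D=\bar B_{19}(o)$ is complete, since a Cauchy sequence converges in each coordinate, uniformly in $n$. A finite subset of $D$ whose $d_\infty$-distances exceed $\varepsilon$ has the same property for some $d_n$. So $D$ is totally bounded by Lemma 4(a), and hence compact. By Dini's theorem,
$$\varepsilon_n:=\max_{D\times D}(d_\infty-d_n)\searrow0 .$$
After discarding finitely many levels, we may assume $\varepsilon_1<1$.

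*Step 2: small groups.* The elements $g\in\varprojlim G_n$ with $d_\infty(go,o)<\infty$ form a group that acts freely and isometrically on $V_\infty$. Define
$$H_i=\{g\in\varprojlim G_n:\ g_i=e,\ d_\infty(go,o)\le18\}.$$
If $g\in H_i$, then $go\in D$ and $d_i(go,o)=0$, so in fact $d_\infty(go,o)\le\varepsilon_i<1$. It follows that $H_i$ is a group.

The group $H_i$ is closed in the product of the finite sets $\{g_n\in G_n:d_n(g_no_n,o_n)\le18\}$. So it is compact and metrizable. Each $H_n$ is the kernel of $H_1\to G_n$, and is thus open and of finite index in $H_1$.

For $x\in B_9(o)$ and $h\in H_i$, both $x$ and $hx$ lie in $D$. Therefore
$$d_\infty(hx,x)\le\varepsilon_i. \tag{7}$$
In particular, $(h,x)\mapsto hx$ is continuous on $H_1\times B_9(o)$. We also have
$$x,y\in B_9(o),\quad x_i=y_i\quad\Longrightarrow\quad y\in H_ix. \tag{8}$$
Indeed, by regularity there are unique $g_n\in G_n$ with $g_nx_n=y_n$. They are compatible, $g_i=e$, and $d_\infty(go,o)\le d_\infty(o,x)+d_\infty(y,o)<18$.

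By (8) and (L), it now suffices to show that some $H_i$ is trivial.

*Step 3: an invariant measure.* Let $Z=H_1\cdot\bar B_2(o)$, a compact subset of $B_3(o)$. Let $Z_n$ be its image in $V_n$. Then $Z=\varprojlim Z_n$ as a topological space, and $Z_n\supset B_2(o_n)$ by (L).

By (8), the fibres of $Z_{n+1}\to Z_n$ are the orbits of the free action of $H_n/H_{n+1}$. Covering maps preserve the measures locally. So the measures
$$\mu^{(n)}=\frac{m_n|_{Z_n}}{[H_1:H_n]}$$
push forward to one another. They define a finite $H_1$-invariant Borel measure $\mu$ on $Z$ whose image in $Z_n$ is $\mu^{(n)}$.

If $x\in Z$ and $d_1(x,o)<1-\varepsilon_1$, then $d_n(x,o)<1$ for all $n$. Hence
$$\mu^{(n)}(B_1(o_n))\ge m_1(B_{1-\varepsilon_1}(o_1))=:c>0 .$$

*Step 4: aligned quadruples.* Lemma 4(b) gives probability measures $\Pi_n$ on aligned quadruples in $Z_n$. Their pair marginals are at most $C'\mu^{(n)}\otimes\mu^{(n)}$, where $C'=6^NC^2/c^2$. Lift each $\Pi_n$ to $Z^4$ by a Borel section of $Z\to Z_n$, and let $\Pi$ be a weak subsequential limit.

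The lifted quadruples are aligned for $d_\infty$ up to an error of $3\varepsilon_n$. So $\Pi$ is concentrated on aligned quadruples.

Let $\sigma$ be a pair marginal of $\Pi$. If $\varphi\ge0$ is continuous and factors through some $Z_j\times Z_j$, then the bounds for $n\ge j$ give
$$\int\varphi\,d\sigma\le C'\int\varphi\,d(\mu\otimes\mu).$$
By Stone–Weierstrass, such functions are uniformly dense among the nonnegative continuous functions on $Z\times Z$. Thus $\sigma\le C'\mu\otimes\mu$.

*Step 5: excluding ties.* By (7) and Steps 3 and 4, Lemma 1 applies to $(Z,d_\infty,\mu)$. Fix $i$ for which its conclusion holds. Since $\mu^{(i)}\ll m_i$, property (C1) lets us choose $(x,y)\in Z^2$ satisfying (1) such that there is a unique geodesic $\gamma$ from $y_i$ to $x_i$ in $V_i$.

Lift $\gamma$ from $y$ to every level, as in (L). The endpoint $x'$ satisfies $x'_i=x_i$ and $d_\infty(x',y)\le d_i(x,y)<6$. So $x'\in B_9(o)$, and $x'\in H_ix$ by (8). The first part of (1) now gives
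$$d_i(x,y)\le d_\infty(x,y)\le d_\infty(x',y)\le d_i(x,y).$$

Suppose $h\in H_i$ satisfies $d_\infty(hx,y)=d_\infty(x,y)$. Since $h_i=e$, it follows that $d_n(hx,y)=d_i(x,y)$ for all $n\ge i$. A geodesic from $y_n$ to $h_nx_n$ therefore projects to a geodesic from $y_i$ to $x_i$, which must be $\gamma$. By uniqueness of path lifting, $hx=x'$.

The action is free, so there is only one such $h$. By the second part of (1), a single element of $H_i$ has Haar measure greater than $1/2$. Hence $H_i$ is trivial. ∎

## 6. Proofs of Theorem A and Corollary C

Let $X$ be an essentially non-branching CD(K,N) space. The next lemma and the iteration after it follow Wang [19].

A *disc with holes* is a closed disc minus the interiors of finitely many, possibly zero, disjoint closed round discs in its interior.

**Lemma 6.** *For every $p\in X$ and $R>0$ there is $r=r(p,R)\in(0,R)$ with the following property. For every $\delta>0$, every loop in $B_r(p)$ is the outer boundary of a continuous map from a disc with holes into $B_R(p)$ whose inner boundary loops have diameter less than $\delta$.*

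**Proof.** Rescaling the metric only changes $K$, so assume $R=100$ and put $U=B_{100}(p)$. Let $\Lambda_n$ be the normal subgroup of $\pi_1(U,p)$ generated by the classes $\alpha\beta\alpha^{-1}$, where $\alpha$ is a path from $p$ and $\beta$ is a loop of diameter less than $1/n$.

The space $U$ is connected and locally path connected. The group $\Lambda_n$ contains the Spanier group of any covering of $U$ by open sets of diameter less than $1/n$. So there is a regular covering $(V_n,o_n)\to(U,p)$ corresponding to $\Lambda_n$ [15, §2.5]. Since $\Lambda_{n+1}\subset\Lambda_n$, these coverings form a tower.

Take $i$ from Proposition 5, and choose $r<1$ such that $B_r(o_i)$ is a chart. For $n\ge i$, the map $B_r(o_n)\to B_r(p)$ is injective, continuous and open. It is onto by path lifting, so it is a homeomorphism. Every loop in $B_r(p)$ based at $p$ therefore lifts to a loop in $V_n$, and its class lies in $\Lambda_n$.

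Any loop in $B_r(p)$ is freely homotopic within that ball to one based at $p$. Choose $n\geq i$ with $1/n<\delta$. The loop is then freely homotopic in $U$ to a finite product $\prod_k\alpha_k\beta_k\alpha_k^{-1}$ with $\operatorname{diam}\beta_k<\delta$. Gluing each $\alpha_k$ to $\alpha_k^{-1}$ in this homotopy gives the required disc with holes. ∎

**Proof of Theorem A.** Put $Q=\bar B_R(p)$ and $\eta_j=2^{-j}R/4$ for $j\ge0$. The balls $B_{r(q,\eta_j/2)}(q)$, $q\in Q$, cover the compact set $Q$. Let $\delta_j\in(0,\eta_j)$ be a Lebesgue number of this cover. Lemma 6 gives:

> $(*_j)$ Every loop in $Q$ of diameter less than $\delta_j$ extends to a disc with holes. The image has diameter at most $\eta_j$, and the inner boundary loops have diameter less than $\delta_{j+1}$.

Let $r=\delta_0/2$, and let $f:\partial\mathbb D\to B_r(p)$ be a loop, where $\mathbb D$ is the closed unit disc. Put $\mathcal D_0=\{\mathbb D\}$.

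Inductively, suppose $f$ is defined and continuous outside the interiors of a finite family $\mathcal D_j$ of disjoint closed discs, and that $\operatorname{diam}f(\partial P)<\delta_j$ for all $P\in\mathcal D_j$. Extend $f$ into each $P$ using $(*_j)$, and let $\mathcal D_{j+1}$ be the family of new holes. All values stay within $r+\sum_j\eta_j<5R/8$ of $p$, so the loops remain in $Q$ and the construction continues.

For $P\in\mathcal D_j$, every value ever assigned on $P$ lies within $\sum_{k\ge j}\eta_k=2\eta_j$ of $f(\partial P)$. These values thus form a set of diameter at most $5\eta_j$.

Let $z\in\mathbb D$. If, for some $j$, the point $z$ lies in no disc of $\mathcal D_j$, then $f$ is already defined and continuous near $z$. Otherwise $z$ lies in a nested sequence of discs $P_j\in\mathcal D_j$, and we define $f(z)$ as the point to which the sets $f(\partial P_j)$ converge. Each $P_j$ is a neighbourhood of $z$, because $P_{j+1}\subset\operatorname{int}P_j$. Also $\operatorname{diam}f(P_j)\le5\eta_j$. So $f$ is continuous at $z$.

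We have extended the loop to a continuous map $\mathbb D\to B_R(p)$. ∎

**Proof of Corollary C.** By Theorem A, $X$ has a simply connected cover $\widetilde X$. By the beginning of Section 4, it is proper and geodesic. It satisfies CD(K,N) locally, since it is covered by charts.

Let $\nu$ be an optimal plan between absolutely continuous measures on $\widetilde X$. Let $\nu_k$ be its restriction to the geodesics contained in $\bar B_k(o)$. By Lemma 2(b), $\nu_k$ is concentrated on a Borel set $\Gamma_k$ on which $\gamma\mapsto\gamma_0$ is injective. Since $\nu_k\nearrow\nu$, the plan $\nu$ is concentrated on $\bigcup_k\bigcap_{l\ge k}\Gamma_l$. The map $\gamma\mapsto\gamma_0$ is injective on this set too. Thus $\widetilde X$ is essentially non-branching.

An essentially non-branching geodesic space with locally finite measure that satisfies CD(K,N) locally satisfies it globally ([5] and [9, Theorem 1.1]). Hence $\widetilde X$ is CD(K,N).

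The remaining statements follow by the classical arguments.

1. A group acting properly and cocompactly by isometries on a simply connected geodesic space is finitely presented [2, I.8.11].
2. For $K>0$, the space $\widetilde X$ is compact by the Bonnet–Myers theorem [16], so the fibres of $\widetilde X\to X$ are finite.
3. Let $K=0$, and choose $r_0$ so that the translates of $B_{r_0}(o)$ are disjoint. By the Bishop–Gromov inequality [16], at most $(1+s/r_0)^N$ deck transformations move $o$ by at most $s$. Displacement is bounded by a constant times word length, which gives the growth bound. ∎

## 7. Proof of Theorem B

Let $X$ be an essentially non-branching MCP(K,N) space. We first note, as in [14], a consequence of (T1): for $a\neq b$, the bisector
$$E(a,b)=\{y:d(a,y)=d(b,y)\}$$
is $m$-null. Otherwise, let $\mu_0$ be the normalized restriction of $m$ to a bounded subset of $E(a,b)$ of positive measure. All couplings of $\mu_0$ with $\frac12(\delta_a+\delta_b)$ have the same cost. The product coupling is then optimal but is not induced by a map, contradicting (T1).

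Since $X$ is proper, $G=\operatorname{Iso}(X,d)$ is locally compact and metrizable in the compact-open topology [4]. Suppose it is not a Lie group, and take $G'$ and $H$ as in (GY). Because $G'/H$ has no small subgroups, every sufficiently small subgroup of $G$ lies in $H$. So (GY) provides nontrivial closed subgroups $H_i\subset H$ that converge to the identity uniformly on compact sets.

These groups need not preserve $m$, so we average over $H$. Put
$$\bar m=\int_Hh_\#m\,dh .$$
This measure is $H$-invariant, fully supported and finite on compact sets. Fix $p\in X$. Each $(X,d,h_\#m)$ is an essentially non-branching MCP(K,N) space. So it has null bisectors, and it is $C$-contracting at $p$ with $C$ independent of $h$. Both properties are preserved by integration over $h$, so they hold for $\bar m$.

Let $Z=H\cdot\bar B_2(p)$ and $\mu=\bar m|_Z$. By Lemma 4(b), the hypotheses of Lemma 1 hold. For large $i$, there is therefore a set of pairs $(x,y)$ of positive $\mu\otimes\mu$-measure with
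$$\lambda_i\{h:d(hx,y)=d(x,y)\}>\tfrac12 .$$
On the other hand, bisectors are $\mu$-null. By Fubini, almost every $(x,y)$ satisfies
$$\lambda_i\{h:hx\ne x,\ d(hx,y)=d(x,y)\}=0 .$$
So for a set of points $x$ of positive measure, the stabilizer of $x$ in $H_i$ has Haar measure greater than $1/2$. Such a subgroup is all of $H_i$. The fixed set of $H_i$ thus has positive $\bar m$-measure.

But $H_i$ is nontrivial, so $ha\ne a$ for some $h\in H_i$ and $a\in X$. The fixed set of $H_i$ is contained in the null set $E(a,ha)$. This contradiction proves Theorem B. ∎

The reduction to small subgroups is the one used for Ricci limits by Cheeger and Colding [3]. Lemma 1 takes the place of their blow-up at regular points.
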